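\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Backscattering Data Determine the Shape, the Density and the Compressibility of a Planar Acoustic Body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a global uniqueness theorem for the inverse backscattering problem for the 2D acoustic equation with two unknown coefficients. The far field of a penetrable body is measured only in the direction opposite to the incident one, for an arc of directions and an interval of frequencies. We show that these data determine the shape of the body, its variable density and its variable compressibility. It suffices that the body is smooth and simply connected and that its density and impedance jump at its boundary. No smallness, convexity or analyticity is assumed, and the coefficients inside are arbitrary smooth positive functions. The theorem has no linear counterpart, since the Born approximation sees only the impedance. The proof rests on a weighted monotonicity estimate for spectral projections of the far field operator.
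\end{abstract}

\section{Introduction}

We establish in this paper global uniqueness for a Coefficient Inverse Problem (CIP) with backscattering data for the equation
\[
\nabla\cdot(\sigma\nabla u)+k^2\beta u=0\quad\text{in }\mathbb R^2 .
\]
Here $1/\sigma$ is the density and $\beta$ is the compressibility. Both equal $1$ outside of a body $D$. The domain $D$ and both functions are unknown, and we prove that the data determine all three (Theorem 5.4).

The data form one function of two variables, the frequency and the incident direction, while we look for two functions of two variables. The linearization at the homogeneous medium is the Fourier transform of $\sigma+\beta-2$, see (2.5). It therefore gives only the impedance $(\sigma\beta)^{-1/2}$, and linearized methods separate the coefficients by varying the scattering angle, see, e.g. \cite{BB}. In 1D even the nonlinear problem gives only the impedance as a function of the travel time. Our theorem shows that in 2D multiple scattering removes this ambiguity.

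We now list the closest results known to us. For the Schr\"odinger equation, the backscattering map is locally invertible or injective for generic potentials \cite{ER,MU,S}, and the data determine the leading singularities of the potential \cite{OPS}. Rakesh and Uhlmann \cite{RU} proved uniqueness when the difference of two potentials has controlled angular derivatives; see also their account of the history of the problem. For the acoustic equation with constant density, uniqueness is known for sound speeds close to a constant \cite{SU,W}. The recent work \cite{GL} describes uniqueness even for one acoustic coefficient as a long-standing open problem and treats perturbations by polynomials of the first degree. In \cite{HZZZ} the convex support of a 3D potential is recovered under a sign condition near its boundary. Two acoustic coefficients are known to be determined by data for all pairs of sources and receivers at two frequencies, see \cite{N} and, for the 2D tool, \cite{B}. We are not aware of an earlier uniqueness theorem for both coefficients with backscattering data.

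Our proof has four steps. First, continuation in $k$ around the logarithmic branch point $k=0$ shows that the data determine the backscattering part of each spectral projection of the far field operator. Second, we use orthogonal polynomials to show that the small eigenvalues of this operator come in pairs, with eigenfunctions close to combinations of $e^{\pm in\theta}$ after a translation. Third, we compare two bodies with the same data. The squared distance between their $n$th spectral projections, multiplied by the weight $\sqrt n$, turns out to be nondecreasing and to tend to zero. This is the key step. It implies that the two far field operators differ by an operator of finite rank. Fourth, we show that this is possible only for equal bodies.

We do not treat the 3D case, several disjoint bodies, or media without a density jump.

\section{Backscattering with two unknown coefficients}

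We identify $x\in\mathbb R^2$ with $z=x_1+ix_2$ and write $\omega=(\cos\theta,\sin\theta)$, $\omega'=(\cos\theta',\sin\theta')$.

\subsection{Model}

Let $D$ be a bounded simply connected domain with $C^\infty$ boundary. Let $\sigma,\beta\in C^\infty(\overline D)$ be positive functions, extended by $1$ outside of $\overline D$. We call the body $(D,\sigma,\beta)$ \emph{admissible} if one of the following two conditions holds:
\begin{gather}
\sigma(x)\ne1\ \text{ and }\ \sigma(x)\beta(x)\neq1\ \text{ for all }x\in\partial D;\tag{2.1}\\
\sigma(x)\ne1\ \text{ for all }x\in\overline D,\ \text{ and }\int_D(\beta-1)\,dx\ne0 .\tag{2.2}
\end{gather}
We use only two consequences of admissibility. The first is that $\sigma\neq 1$ on $\partial D$. The second is that for some $k=k_*$ with $\operatorname{Im}k_*>0$ the interior transmission problem
\begin{equation}
\Delta u+k^2u=0,\quad \nabla\cdot(\sigma\nabla v)+k^2\beta v=0\ \text{ in }D,\qquad u=v,\quad\partial_\nu u=\sigma\partial_\nu v\ \text{ on }\partial D\tag{2.3}
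\end{equation}
has only the zero solution $u,v\in H^1(D)$. Indeed, under (2.1) problem (2.3) has no eigenvalues $k^2=it$ with large $t>0$ \cite[Theorem 1.1]{V}. Under (2.2) its eigenvalues form a discrete subset of $\mathbb C$ \cite{BCH}.

For $k>0$ let $u\in H^1_{loc}(\mathbb R^2)$ be the solution of $\nabla\cdot(\sigma\nabla u)+k^2\beta u=0$ for which $u-e^{ik\omega\cdot x}$ is outgoing. Its far field pattern in the direction $\omega'$ is $-e^{i\pi/4}(8\pi k)^{-1/2}F(k,\theta',\theta)$, where
\begin{equation}
F(k,\theta',\theta)=\int_D\Big[(\sigma-1)\nabla u\cdot\nabla e^{-ik\omega'\cdot x}-k^2(\beta-1)\,u\,e^{-ik\omega'\cdot x}\Big]dx .\tag{2.4}
\end{equation}

\medskip\noindent
\textbf{Coefficient Inverse Problem.} \emph{The values $F(k,\theta+\pi,\theta)$ are given for $k$ in an open interval of $(0,\infty)$ and for $\theta$ in an open arc. Find $D$, $\sigma$ and $\beta$.}
\medskip

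Replacing $u$ in (2.4) with $e^{ik\omega\cdot x}$ gives the Born approximation of these data,
\begin{equation}
-k^2\int_D(\sigma+\beta-2)\,e^{2ik\omega\cdot x}dx.\tag{2.5}
\end{equation}
Below a tilde marks the objects which belong to a second admissible body.

\subsection{An equivalent spectral problem}

Let $X=H^1(D)$. Its antidual $X^*$ consists of the distributions of $H^{-1}(\mathbb R^2)$ supported in $\overline D$. Define $V_k:X\to X^*$ by
\[
\langle V_kv,w\rangle=\int_D\big[(\sigma-1)\nabla v\cdot\nabla\overline w-k^2(\beta-1)v\overline w\big]dx .
\]
Let $G_k:X^*\to X$ be the convolution with $G_k(x)=\frac i4H_0^{(1)}(k|x|)$. It is holomorphic in $k$ on the Riemann surface $\mathcal R$ of the logarithm. An incident field $u$ produces in $D$ the total field $v=(I+G_kV_k)^{-1}u$.

For $k=i$ the operator $I+G_kV_k$ is invertible by the Lax--Milgram lemma. Since $G_k-G_i$ and $V_k-V_i$ are compact, the analytic Fredholm theorem shows that
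\[
A_k=V_k(I+G_kV_k)^{-1}
\]
is meromorphic on $\mathcal R$. By uniqueness for the forward problem, the inverse exists whenever $0\le\arg k<\pi$.

Let $\mathcal H=L^2((0,2\pi),d\theta/2\pi)$ and $e_a=e^{ia\theta}$. Denote the Fourier coefficients of $\varphi\in\mathcal H$ by $\varphi_a$, and put $\|\varphi\|_1=\sum_a|\varphi_a|$. The symbol $\|\cdot\|$ means the norm of $\mathcal H$ for functions of $\theta$, and the norm of $X$ for functions of $x$. For $k>0$ set
\[
H\varphi=\int_0^{2\pi}e^{ik\omega\cdot x}\varphi(\theta)\frac{d\theta}{2\pi}\in X,\qquad T=T(k)=H^*A_kH .
\]
The far field operator $T$ has the analytic kernel $F(k,\theta',\theta)$, so it is of trace class.

We recall its standard properties. We have $V_k^*=V_k$ and $G_k-G_k^*=\frac i2HH^*$, because $HH^*$ is the convolution with $J_0(k|x|)$. Hence $T^*-T=\frac i2T^*T=\frac i2TT^*$. Thus $T$ is normal, and its nonzero eigenvalues satisfy
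\begin{equation}
\operatorname{Im}(1/\lambda)=1/4 .\tag{2.6}
\end{equation}
Consider the antiunitary involution $(\Theta\varphi)(\theta)=\overline{\varphi(\theta+\pi)}$. The reciprocity relation reads $\Theta T\Theta=T^*$. Hence $\Theta$ commutes with all spectral projections of $T$. It also commutes with the multiplication by $e^{ik\omega\cdot y}$ for every $y\in\mathbb R^2$, and $\Theta e_a=(-1)^ae_{-a}$.

For $\lambda\ne0$ let $P_\lambda$ be the orthogonal projection on $\ker(T-\lambda)$. For an operator $B$ with a smooth kernel $B(\theta',\theta)$ put $B^\sharp(\theta)=B(\theta+\pi,\theta)$. The next lemma uses the known relation between the sheets of the scattering matrix in even dimensions, see \cite{CH}, which we derive in the form needed here.

\medskip\noindent
\textbf{Lemma 2.1.} \emph{If two admissible bodies have the same data, then $P_\lambda^\sharp=\wt P_\lambda^\sharp$ for all $k>0$ and all $\lambda\neq0$.}
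\medskip

\textbf{Proof.} The function $F(k,\theta+\pi,\theta)$ is analytic in $\theta$ and meromorphic in $k\in\mathcal R$. Hence the two functions coincide identically. Fix $k>0$ and an integer $m\ge1$. At the point $ke^{-2\pi im}\in\mathcal R$ the plane waves and $V_k$ are unchanged, while $G_k$ becomes $G_k+imHH^*$. We have
\[
I+(G_k+imHH^*)V_k=(I+imHH^*A_k)(I+G_kV_k),
\]
and $I+imT$ is invertible by (2.6). So this point is not a pole, and the continuation of $T$ to it is $T(I+imT)^{-1}$.

The Fourier coefficients of $B^\sharp$ are $\tr(U_aB)$, where $(U_a\varphi)(\theta)=e^{-ia\theta}\varphi(\theta+\pi)$ is unitary. Therefore the meromorphic function
\[
g(\tau)=\sum_{\lambda\neq0}\frac{\tr(U_aP_\lambda)-\tr(U_a\wt P_\lambda)}{\tau+1/\lambda}
\]
vanishes at $\tau=i,2i,\dots$ By (2.6), $|\tau+1/\lambda|^{-1}\le|\lambda|(1+4|\tau|)$ for $\operatorname{Im}\tau\ge0$. Hence $g(\tau)/(\tau+i)$ is bounded in the upper half plane. Its zeros violate the Blaschke condition, so $g\equiv0$. All residues of $g$ therefore vanish. $\square$

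\medskip
Thus it suffices to solve the following problem.

\medskip\noindent
\textbf{Reduced Problem.} \emph{Find the body from the functions $P_\lambda^\sharp$, given for all $k>0$ and $\lambda\ne0$.}
\medskip

If $v_1,\dots,v_d$ is an orthonormal basis of an eigenspace with $\Theta v_j=v_j$, then $\overline{P^\sharp_\lambda}=\sum v_j^2$. For $d=1$ this determines the eigenfunction up to its sign. The difficulty comes from multiple eigenvalues, which are present for all $k$ if, e.g., the body has a threefold rotational symmetry.

\section{Small eigenvalues of the far field operator}

In this section we consider one body and assume that $0\in D$. Let $R$ bound both $\max_{\overline D}|z|$ and the norm of the multiplication by $z$ in $X$. Let $0<k<k_0\le1/R$. Everywhere below $C$ denotes constants which depend only on the bodies, and \emph{not on $k$ or $n$}. Constants $C_k$ may depend on $k$. The words ``for large $n$'' mean $n\ge n(k)$.

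\subsection{Passage to harmonic functions}

Let $h_a=z^a/a!$ and $h_{-a}=\overline z^a/a!$ for $a\ge0$. Let $Y$ be the closed span of these functions in $X$. Each $h\in Y$ is $f+\overline g$ with holomorphic $f,g$ and $g(0)=0$. The Poincar\'e inequality gives
\begin{equation}
\|f\|+\|g\|\le C\|h\|.\tag{3.1}
\end{equation}
Define $E:\mathcal H\to Y$ by
\[
E\varphi=\sum_{a\in\mathbb Z}\varphi_a(ik/2)^{|a|}h_a .
\]
This operator is injective, has dense range, and $E\Theta\varphi=\overline{E\varphi}$. Put $\mathcal If=\int_0^zf$. The Vekua operator \cite{Ve} is
\[
W_k(f+\overline g)=\sum_{p\ge0}\frac{(-k^2/4)^p}{p!}\Big(\overline z^p\,\mathcal I^pf+z^p\,\overline{\mathcal I^pg}\Big).
\]
The operator $\mathcal I$ is compact on the holomorphic functions of $X$. So $W_k:Y\to X$ is entire in $k$ and differs from the inclusion by a compact operator. It is injective, because $W_kh-h$ vanishes at $0$ to a higher order than $h$. The series for Bessel functions gives $(k/2)^{|a|}W_kh_a=J_{|a|}(k|x|)e^{ia\arg z}$. Hence $W_kh$ solves the Helmholtz equation, $H=W_kE$, and
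\[
T=E^*N_kE,\qquad N_k=W_{\overline k}^*A_kW_k:Y\to Y .
\]
The next lemma is in the spirit of the factorization method \cite{KG}. We need its first constant to be independent of $k$.

\medskip\noindent
\textbf{Lemma 3.1.} \emph{For all $k\in(0,k_0)$ outside of a countable set,}
\begin{equation}
\|E\varphi\|+\|N_kE\varphi\|\le C|\langle T\varphi,\varphi\rangle|^{1/2}+C_k\|T\varphi\|,\qquad\forall\varphi\in\mathcal H.\tag{3.2}
\end{equation}

\textbf{Proof.} Since $\partial D$ is connected, there is a positive $\mu\in C^\infty(\overline D)$ which equals $\sigma$ near $\partial D$ and differs from $1$ everywhere in $\overline D$. Extend it by $1$. Write $\mathcal Dv=(v,\nabla v)$, and put
\[
\langle V^\flat v,w\rangle=\int_D(\mu-1)\mathcal Dv\cdot\mathcal D\overline w\,dx,\qquad A^\flat=V^\flat(I+G_iV^\flat)^{-1}.
\]
For $h\in Y$ let $v=(I+G_iV^\flat)^{-1}h$. Then $v=h+s$, where $s\in H^1(\mathbb R^2)$ solves $(1-\Delta)s=-V^\flat v$. Testing this equation with $s$ gives
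\[
\langle A^\flat h,h\rangle=\int_D(\mu-1)|\mathcal Dh|^2-\int_{\mathbb R^2}\mu|\mathcal Ds|^2=\int_D(\mu-1)|\mathcal Dh+\mathcal Ds|^2+\int_{\mathbb R^2}|\mathcal Ds|^2 .
\]
So this form lies between $\int_D(1-1/\mu)|\mathcal Dh|^2$ and $\int_D(\mu-1)|\mathcal Dh|^2$. It defines an operator $N^\flat$ on $Y$, independent of $k$, with $\|h\|^2\le C|\langle N^\flat h,h\rangle|$.

In $D$ we have $-\nabla\cdot(\mu\nabla v)+\mu v=h$. So $v$ is bounded by $C\|h\|$ in $H^2$ near the support of $\sigma-\mu$. Hence the map $h\mapsto(V_k-V^\flat)v$ is compact. Since $G_k-G_i$ is compact too, the resolvent identity shows that $A_k-A^\flat$ is compact on $Y$. Thus $N_k-N^\flat$ is compact.

Let $k=k_*$, $N_kh=0$ and $u=W_kh$. The distribution $A_ku$ annihilates all functions $J_{|a|}(k|x|)e^{ia\arg z}$. By the addition theorem, $G_k*A_ku$ vanishes for large $|x|$, and hence outside of $\overline D$. So $u$ and $(I+G_kV_k)^{-1}u$ solve (2.3). Therefore $u=0$ and $h=0$. By the analytic Fredholm theorem, $N_k$ is invertible for all $k>0$ outside of a countable set.

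For such $k$ the operator $E^*N_k$ is injective. By the usual weak compactness argument, for every $\eta>0$
\[
\|(N_k-N^\flat)h\|\le\eta\|h\|+C_{k,\eta}\|E^*N_kh\|.
\]
Take $h=E\varphi$ and a small $\eta$ depending only on $N^\flat$. Since $\langle N_kh,h\rangle=\langle T\varphi,\varphi\rangle$ and $E^*N_kh=T\varphi$, we obtain (3.2). $\square$

\medskip
We call these values of $k$ \emph{regular}. For them $T$ is injective. Apply (3.2) to $\varphi$ and to $T^{-1}\varphi$. For all sufficiently small $t>0$, depending on $k$, we obtain:
\begin{align}
&\varphi\text{ in the spectral subspace }\{|\lambda|\le t^2\}\ \Longrightarrow\ \|E\varphi\|\le Ct\|\varphi\|,\tag{3.3}\\
&\varphi\text{ in the spectral subspace }\{|\lambda|\ge t^2\}\ \Longrightarrow\ \varphi=E^*y,\ \ \|y\|\le Ct^{-1}\|\varphi\|.\tag{3.4}
\end{align}
In (3.4) $y=N_kET^{-1}\varphi$.

\subsection{A special orthogonal system in $H^1(D)$}

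Let $p_n(z)=z^n+\dots$ be obtained from $1,z,z^2,\dots$ by orthogonalization in $X$. If $p_n=(z-\zeta)r$, then $r\perp p_n$, so $\zeta\|r\|^2=\langle zr,r\rangle$. Hence all zeros of $p_n$ lie in $\{|z|\le R\}$. Let $x_n$ be their arithmetic mean, and put
\[
\gamma_n=\|p_n\|/n!,\qquad\rho_n=(k/2)^n\gamma_n,\qquad m_n(\theta)=e^{ik\omega\cdot x_n}.
\]
The numbers $x_n$ and $\gamma_n$ do not depend on $k$. We have $\|p_n\|\le\|zp_{n-1}\|$. Comparing the coefficients of $z^n$ in $p_{n+1}$ and $zp_n$ gives $(n+1)x_{n+1}-nx_n=\langle zp_n,p_n\rangle/\|p_n\|^2$. Therefore
\begin{equation}
\frac{\gamma_n}{\gamma_{n-1}}\le\frac Rn,\qquad\frac{\rho_n}{\rho_{n-1}}\le\frac{kR}{2n},\qquad|x_{n+1}-x_n|\le\frac{2R}{n+1}.\tag{3.5}
\end{equation}
For an entire function $f$ and for $\varphi\in\mathcal H$ denote
\[
|f|_{n,x}=\sum_{b<n}(2/k)^b|f^{(b)}(x)|,\qquad f_\varphi(z)=\sum_{a\ge0}\varphi_a\frac{(ikz/2)^a}{a!}.
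\]

\medskip\noindent
\textbf{Lemma 3.2.} \emph{Let $n\ge4$.}

(a) \emph{If $r$ is a polynomial of degree less than $n$, then $|r|_{n,x_n}\le C\|r\|/\rho_{n-1}$.}

(b) \emph{Let $\sup_a|\varphi_a|\le1$. Write $f_\varphi=r+p_nQ$, where $\deg r<n$ and $Q$ is entire. Then $\|p_nQ\|\le C\rho_n$ and $|p_nQ|_{n,x_n}\le Ck/n$.}
\medskip

\textbf{Proof.} (a) The location of the zeros gives $|p_j^{(b)}(x_n)|\le j!(2R)^{j-b}/(j-b)!$. Hence $|p_j|_{n,x_n}\le e\|p_j\|/\rho_j$. Expand $r$ in the orthogonal system $p_j$, and note that $\sum_{j<n}1/\rho_j\le2/\rho_{n-1}$ by (3.5).

(b) We have $|f_\varphi^{(b)}|\le2(k/2)^b$ in $\{|z|\le R\}$. The function $Q^{(l)}(z)/l!$ is the divided difference of $f_\varphi$ at the zeros of $p_n$ and at the point $z$ taken $l+1$ times. By the Hermite--Genocchi formula,
\begin{equation}
|Q^{(l)}(z)|/l!\le2(k/2)^{n+l}/(n+l)!,\qquad|z|\le R .\tag{3.6}
\end{equation}
The cases $l=0,1$ give the first estimate.

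Let $x_n+\zeta_1,\dots,x_n+\zeta_n$ be the zeros of $p_n$, and let $s_t$ be the elementary symmetric functions of the numbers $\zeta_j$. Then $s_1=0$ and $|\zeta_j|\le2R$. Since $|1+w|^2\le\exp(2\operatorname{Re}w+|w|^2)$,
\[
\Big|\sum_ts_tw^t\Big|=\prod_j|1+\zeta_jw|\le\exp(2nR^2|w|^2).
\]
The Cauchy estimate on $|w|=1/(R\sqrt n)$ yields $|s_t|\le e^2(R\sqrt n)^t$. Multiply the Taylor series of $p_n$ and $Q$ at $x_n$. The order $n-t+l$ is less than $n$ only if $l<t$. Using (3.6) and $(n+l)!/(n+l-t)!\ge n!/(n-t)!\ge(n/e)^t$, we obtain
\[
|p_nQ|_{n,x_n}\le2\sum_{t=2}^n\sum_{l<t}(k/2)^t|s_t|\frac{(n+l-t)!}{(n+l)!}\le2e^2\sum_{t\ge2}t\Big(\frac{ekR}{2\sqrt n}\Big)^t\le\frac{Ck}n .\qquad\square
\]

\subsection{Two estimates of Fourier coefficients}

\noindent
\textbf{Lemma 3.3.} \emph{For large $n$,}
\begin{align}
\sum_{|a|<n}|(m_n\varphi)_a|&\le C\frac{\|E\varphi\|}{\rho_{n-1}}+\frac{Ck}n\|\varphi\|,\qquad\forall\varphi\in\mathcal H,\tag{3.7}\\
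\sum_{|a|\ge n}|(m_n\varphi)_a|&\le C\rho_n\|y\|+\frac{Ck}n\|\varphi\|,\qquad\varphi=E^*y,\ \ \forall y\in Y.\tag{3.8}
\end{align}

\textbf{Proof.} Since $E\Theta\varphi=\overline{E\varphi}$ and $\Theta E^*y=E^*\overline y$, it suffices to estimate the terms with $a\ge0$. We assume that $2^{-n}\le k/n$. Factor
\[
m_n=\alpha_+\alpha_-,\qquad\alpha_+=\exp(ik\overline{x}_ne^{i\theta}/2),\quad\alpha_-=\exp(ikx_ne^{-i\theta}/2).
\]
The functions $\alpha_+^{\pm1}$ contain only the modes $e_t$ with $t\ge0$, and $\alpha_-^{\pm1}$ only the modes $e_{-t}$. In all cases the coefficients are bounded by $2^{-t}/t!$. Termwise differentiation shows that
\begin{equation}
(\alpha_-\varphi)_b=(ik/2)^{-b}f_\varphi^{(b)}(x_n),\qquad b\ge0 .\tag{3.9}
\end{equation}

We prove (3.7). Let $c=\alpha_-\varphi$ and $S=\|E\varphi\|/\rho_{n-1}+(k/n)\|\varphi\|$. Write $f_\varphi=r+p_nQ$. By (3.1) and Lemma 3.2(b), $\|r\|\le C\|E\varphi\|+C\rho_n\|\varphi\|$. Hence Lemma 3.2, (3.5) and (3.9) give
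\begin{equation}
\sum_{0\le b<n}|c_b|=|f_\varphi|_{n,x_n}\le CS.\tag{3.10}
\end{equation}
We also need the coefficients $c_b$ with $b<0$. Since $\varphi=\alpha_-^{-1}c$,
\[
\sum_{a\ge0}2^{-a}|\varphi_a|\le e\sum_{b\ge0}2^{-b}|c_b|\le CS+C2^{-n}\|\varphi\|\le CS .
\]
The same holds for $\Theta\varphi$. So $\sum_{a\in\mathbb Z}2^{-|a|}|\varphi_a|\le CS$, and therefore $\sum_{b<0}2^{-|b|}|c_b|\le CS$. Together with (3.10), this gives
\[
\sum_{0\le a<n}|(\alpha_+c)_a|\le2\sum_{0\le b<n}|c_b|+2\sum_{b<0}2^{-|b|}|c_b|\le CS .
\]

We prove (3.8) by duality. Let $\xi=\sum_{a\ge n}\xi_ae_a$ be a finite sum with $|\xi_a|\le1$, and let $\eta=m_n^{-1}\xi$. Then $|\eta_a|\le4$ and $\sum_{a<0}|\eta_a|\le C2^{-n}$. The function $\alpha_-\eta=\alpha_+^{-1}\xi$ has no modes below $n$. So $|f_\eta|_{n,x_n}=0$ by (3.9). Write $f_\eta=r+p_nQ$. Taylor's formula and Lemma 3.2(b) give
\[
|r|_{n,0}\le2|r|_{n,x_n}=2|p_nQ|_{n,x_n}\le Ck/n .
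\]
Define $\widehat\eta\in\mathcal H$ by $E\widehat\eta=p_nQ$. It is obtained from $\eta$ by removing the negative modes and the coefficients of $r$. Hence $\|\eta-\widehat\eta\|\le Ck/n$, while $\|E\widehat\eta\|\le C\rho_n$. Thus
\[
|\langle m_n\varphi,\xi\rangle|\le|\langle y,E\widehat\eta\rangle|+|\langle\varphi,\eta-\widehat\eta\rangle|\le C\rho_n\|y\|+(Ck/n)\|\varphi\| .
\]
Taking the supremum over $\xi$, we obtain (3.8). $\square$

\subsection{Localization of eigenfunctions}

For a number $L>1$ denote
\[
\Sigma_n=\{\text{eigenvalues }\lambda\text{ of }T:\ \rho_n/L<|\lambda|^{1/2}<L\rho_n\}.
\]
Let $P_n$ be the spectral projection of $T$ for $\Sigma_n$, and let $\Pi_n$ be the one for $\{|\lambda|^{1/2}>\rho_n/L\}$. Let $\Pi_n^0$ be the orthogonal projection on the span of $e_a$, $|a|\le n$.

\medskip\noindent
\textbf{Theorem 3.1.} \emph{Fix a sufficiently large $L$, independent of $k$. Let $k$ be regular. Then all sufficiently small eigenvalues of $T$ belong to the sets $\Sigma_n$. For large $n$ we have $P_n=\Pi_n-\Pi_{n-1}$ and}
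\begin{gather}
\|m_n\Pi_jm_n^{-1}-\Pi_j^0\|\le Ck/n,\qquad j=n-1,\ n,\tag{3.11}\\
\sum_{|a|\ne n}|(m_n\varphi)_a|\le(Ck/n)\|\varphi\|,\qquad\forall\varphi\in\ran P_n.\tag{3.12}
\end{gather}
\emph{In particular, $\Pi_n$ has rank $2n+1$ and $P_n$ has rank $2$.}
\medskip

\textbf{Proof.} Suppose that $\varphi$ is a unit eigenfunction with $L\rho_n\le|\lambda|^{1/2}\le\rho_{n-1}/L$. Adding (3.7) and (3.8) and using (3.3), (3.4), we obtain $1\le\|m_n\varphi\|_1\le C/L+Ck/n$. This is impossible for large $L$ and $n$. Since $\rho_{n-1}/\rho_n\to\infty$, the small eigenvalues lie in the disjoint sets $\Sigma_n$, and $P_n=\Pi_n-\Pi_{n-1}$.

Now apply (3.3) with $t=L\rho_n$ and (3.4) with $t=\rho_{n-1}/L$. Lemma 3.3 and (3.5) give
\begin{equation}
\begin{aligned}
\|\Pi^0_{n-1}m_n\varphi\|_1&\le(Ck/n)\|\varphi\|&&\text{for }\varphi\in\ran(I-\Pi_{n-1}),\\
\|(I-\Pi^0_{n-1})m_n\varphi\|_1&\le(Ck/n)\|\varphi\|&&\text{for }\varphi\in\ran\Pi_{n-1}.
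\end{aligned}\tag{3.13}
\end{equation}
This proves (3.11) for $j=n-1$. Next,
\begin{equation}
\|e^{ik\omega\cdot y}-1\|_1\le e^{k|y|}-1,\qquad y\in\mathbb R^2 .\tag{3.14}
\end{equation}
So $\|m_{n+1}/m_n-1\|_1\le Ck/n$ by (3.5), and the case $j=n$ follows.

Finally, let $\varphi\in\ran P_n$ and $\|\varphi\|=1$. Use the first line of (3.13), and the second line with $n+1$ instead of $n$. The left hand side $M<\infty$ of (3.12) then satisfies
\[
M\le(Ck/n)(1+\|m_n\varphi\|_1)\le(Ck/n)(3+M).
\]
This gives (3.12) for large $n$. $\square$

\medskip
A translation of the body conjugates $T$ by a multiplier $e^{ik\omega\cdot y}$. Hence Theorem 3.1 holds without the assumption $0\in D$, with all points $x_n$ shifted by the same vector.

\section{A weighted comparison of two bodies}

Consider two admissible bodies with the same data. We use the same $L$ for both of them, and we call $k$ regular if it is regular for both. We decrease $k_0$ so that $2k_0|x_n-\wt x_n|\le\pi$ for all $n$.

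We need an elementary fact. If $P,P'$ are orthogonal projections with $\|P-P'\|<1$, then $U=P'(PP'P)^{-1/2}$ maps $\ran P$ unitarily onto $\ran P'$. It commutes with $\Theta$ if $P$ and $P'$ do. Since $(PP'P)^{1/2}\ge PP'P$,
\begin{equation}
\|U\varphi-\varphi\|^2\le2\|(I-P')\varphi\|^2,\qquad\varphi\in\ran P.\tag{4.1}
\end{equation}
Apply this to $m_n^{-1}(\Pi^0_n-\Pi^0_{n-1})m_n$ and $P_n$, and let $\varphi^n$ be the image of $m_n^{-1}e_n$. Then $\varphi^n,\Theta\varphi^n$ is an orthonormal basis of $\ran P_n$. By (3.11), (3.12) and (4.1),
\begin{equation}
\|m_n\varphi^n-e_n\|_1\le Ck/n,\qquad\overline{P_n^\sharp}=2\varphi^n\cdot\Theta\varphi^n=2m_n^{-2}\big((-1)^n+O(k/n)\big),\tag{4.2}
\end{equation}
uniformly in $\theta$.

\medskip\noindent
\textbf{Lemma 4.1.} \emph{For regular $k$ and large $n$ we have $\Sigma_n=\wt\Sigma_n$, $P_n^\sharp=\wt P_n^\sharp$ and $|x_n-\wt x_n|\le C/n$.}
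\medskip

\textbf{Proof.} Let $\lambda\in\Sigma_n$. If $\lambda$ is simple, then $\overline{P_\lambda^\sharp}$ is the square of an eigenfunction. If it is double, then $P_\lambda=P_n$ and (4.2) applies. In both cases $P_\lambda^\sharp\ne0$. By Lemma 2.1, $\lambda$ is an eigenvalue of $\wt T$. By symmetry, $T$ and $\wt T$ have the same small eigenvalues.

By (3.5), two small eigenvalues lie in the same set $\Sigma_n$ exactly when the ratio of their moduli is between $L^{-4}$ and $L^4$. The same holds for $\wt T$. Hence there is an integer $l=l(k)$ with $\Sigma_n=\wt\Sigma_{n+l}$ for large $n$, and so
\[
L^{-2}(k/2)^l\le\gamma_n/\wt\gamma_{n+l}\le L^2(k/2)^l .
\]
Since $\wt\gamma_{n+1}/\wt\gamma_n\to0$, the integer $l$ is the same for all regular $k$. Then $(k_1/k_2)^l\le L^4$ for all regular $k_1,k_2$, which forces $l=0$.

Summing the identities of Lemma 2.1 over $\Sigma_n$, we obtain $P_n^\sharp=\wt P_n^\sharp$. By (4.2), $|e^{2ik\omega\cdot(x_n-\wt x_n)}-1|\le Ck/n$ for all $\omega$. Take $\omega$ parallel to $x_n-\wt x_n$. $\square$

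\medskip
By Lemma 4.1 and (3.14), estimates (3.11) and (3.12) hold for the second body with the same multiplier $m_n$ as for the first one. We measure the distance between the bodies by the functional
\begin{equation}
\Phi_n=\tfrac12\|\Pi_n-\wt\Pi_n\|_{HS}^2=2n+1-\tr(\Pi_n\wt\Pi_n),\tag{4.3}
\end{equation}
where $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. The operator $\Pi_n-\wt\Pi_n$ has rank at most $4n+2$ and norm at most $Ck/n$. Hence
\begin{equation}
0\le\Phi_n\le C/n .\tag{4.4}
\end{equation}

\section{Theorems}

\subsection{Formulations of theorems}

\noindent
\textbf{Theorem 5.1} (weighted monotonicity)\textbf{.} \emph{Let two admissible bodies have the same data, and let $k_0$ be sufficiently small. Then for every regular $k\in(0,k_0)$ the sequence $\sqrt n\,\Phi_n$ is nondecreasing for large $n$.}

\medskip\noindent
\textbf{Theorem 5.2.} \emph{Under the conditions of Theorem 5.1, the operator $T(k)-\wt T(k)$ has finite rank.}
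\medskip

Let $q\in C^\infty(\overline D)$ be real, and let $0$ not be a Dirichlet eigenvalue of $-\Delta+q$ in $D$. Denote by $\Lambda_q$ the Dirichlet-to-Neumann (DtN) map of this operator. The next statement is a nonlinear analog of Luecking's finite rank theorem for Toeplitz operators \cite{Lu}.

\medskip\noindent
\textbf{Theorem 5.3.} \emph{If $\Lambda_q-\Lambda_{\wt q}$ has finite rank, then $q=\wt q$.}
\medskip

Our main result is the following one.

\medskip\noindent
\textbf{Theorem 5.4} (global uniqueness)\textbf{.} \emph{Let $(D,\sigma,\beta)$ and $(\wt D,\wt\sigma,\wt\beta)$ be admissible bodies. Suppose that}
\[
F(k,\theta+\pi,\theta)=\wt F(k,\theta+\pi,\theta)
\]
\emph{for all $k$ in a nonempty open interval of $(0,\infty)$ and all $\theta$ in a nonempty open arc. Then $D=\wt D$, $\sigma=\wt\sigma$ and $\beta=\wt\beta$.}

\medskip\noindent
\textbf{Remarks 5.1:}
\begin{enumerate}
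\item \emph{Condition (2.1) concerns only the boundary values. Inside the body both contrasts may be large and may change sign, and the sound speed may produce caustics and trapped rays.}
\item \emph{Condition (2.2) includes the bodies with $\sigma>1$ and $\beta=1/\sigma$. Their impedance equals that of the background everywhere.}
\item \emph{With $\sigma=1/\varepsilon$ and $\beta$ equal to the permeability, the equation describes an electromagnetic cylinder in the $H$-polarization. Thus the backscatter in one polarization determines both the permittivity $\varepsilon$ and the permeability of an admissible cylinder.}
\end{enumerate}

\subsection{Proof of Theorem 5.1}

Let $\varphi=\varphi^n$. Let $\wt\varphi$ be its image under the unitary map $U:\ran P_n\to\ran\wt P_n$ of section 4, and put $\delta=\wt\varphi-\varphi$. Then $\wt\varphi,\Theta\wt\varphi$ is an orthonormal basis of $\ran\wt P_n$. By (3.11), (3.12), (4.1) and (4.2),
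\begin{equation}
\|m_n\wt\varphi-e_n\|_1\le Ck/n,\qquad\|\delta\|^2\le2\|P_n-\wt P_n\|_{HS}^2\le8(\Phi_n+\Phi_{n-1}).\tag{5.1}
\end{equation}

We first compute the increment of $\Phi_n$. We have $\Pi_n\wt\Pi_n-\Pi_{n-1}\wt\Pi_{n-1}=\Pi_n\wt P_n+P_n\wt\Pi_{n-1}$. All these projections commute with $\Theta$. Also, $(I-\Pi_n)\varphi=0$ and $\wt\Pi_{n-1}\wt\varphi=0$. Hence (4.3) gives
\begin{equation}
\Phi_n-\Phi_{n-1}=\tr\big((I-\Pi_n)\wt P_n\big)-\tr\big(\wt\Pi_{n-1}P_n\big)=2\|(I-\Pi_n)\delta\|^2-2\|\wt\Pi_{n-1}\delta\|^2 .\tag{5.2}
\end{equation}
So we have to bound the low modes of $\delta$ by its high modes.

By Lemma 4.1, $\wt\varphi\cdot\Theta\wt\varphi=\varphi\cdot\Theta\varphi$ pointwise, that is, $\delta\cdot\Theta\wt\varphi+\varphi\cdot\Theta\delta=0$. Put $d=m_n\delta$ and multiply this identity by $(-1)^ne_nm_n^2$. The norm $\|\cdot\|_1$ dominates the uniform norm. Hence (4.2) and (5.1) imply that
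\[
\|d+(-1)^ne_{2n}\Theta d\|\le(Ck/n)\|\delta\| .
\]
The Fourier coefficient of $e_{2n}\Theta d$ with the index $a$ has the modulus $|d_{2n-a}|$. If $|a|<n$, then $2n-a>n$. Therefore
\[
\|\Pi^0_{n-1}d\|\le\|(I-\Pi^0_n)d\|+(Ck/n)\|\delta\| .
\]
Using (3.11) for both bodies, we obtain
\[
\|\wt\Pi_{n-1}\delta\|\le\|(I-\Pi_n)\delta\|+(Ck/n)\|\delta\| .
\]
Square this inequality and use (5.1) and (5.2). This gives
\[
\Phi_{n-1}-\Phi_n\le(Ck/n)(\Phi_n+\Phi_{n-1}).
\]
Hence $\Phi_{n-1}\le(1+3Ck/n)\Phi_n$ for large $n$. Since $C$ does not depend on $k$, we can choose $k_0$ with $3Ck_0\le1/2$. It remains to note that $1+1/(2n)\le\sqrt{n/(n-1)}$. $\square$

\subsection{Proof of Theorem 5.2}

By (4.4), the nonnegative sequence $\sqrt n\,\Phi_n$ tends to zero. By Theorem 5.1, it vanishes for large $n$. Hence $P_n=\wt P_n$ for large $n$.

If the set $\Sigma_n=\wt\Sigma_n$ consists of one point, then $T=\wt T$ on $\ran P_n$. Otherwise it consists of two eigenvalues, which are simple for both operators. For each of them Lemma 2.1 gives $v^2=\wt v^2$, where $v,\wt v$ are unit eigenfunctions fixed by $\Theta$. These functions are analytic, so $v=\pm\wt v$. Again $T=\wt T$ on $\ran P_n$. Since $T$ is injective, the spaces $\ran P_n$ with large $n$ span a subspace of finite codimension. $\square$

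\subsection{Proof of Theorem 5.3}

We use the standard boundary determination \cite{LU,SyU}. The map $\Lambda_q$ is a classical pseudodifferential operator on $\partial D$ with the principal symbol $|\xi|$. Suppose that $j\ge0$ and that the normal derivatives of $q-\wt q$ of orders less than $j$ vanish on $\partial D$. Then $\Lambda_q-\Lambda_{\wt q}$ has order at most $-j-1$, and its symbol of this order is a nonzero multiple of $\partial_\nu^j(q-\wt q)|\xi|^{-j-1}$.

An operator with a nonzero principal symbol of order $m$ is not compact from $H^m$ to $L^2$. So a classical pseudodifferential operator of finite rank has zero full symbol. Hence $p=q-\wt q$ vanishes on $\partial D$ to infinite order. Extend $q,\wt q$ to functions of $C_0^\infty(\Omega)$ which coincide outside of $D$, where $\Omega\supset\overline D$ is a disk. By Green's formula, the bilinear form
\begin{equation}
\int_Dp\,w\,\wt w\,dx,\qquad\Delta w=qw,\quad\Delta\wt w=\wt q\wt w\ \text{ in }D,\tag{5.3}
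\end{equation}
has finite rank.

Suppose that $p\not\equiv0$. We use the solutions of Bukhgeim \cite{B}, with a phase having several critical points as in \cite{GT}. Take an arbitrary number $M$ of distinct points $z_1,\dots,z_M$ with $p(z_j)\ne0$. Choose polynomials $\Psi$ and $a_j$ with $\Psi'=\prod_j(z-z_j)$ and $a_j(z_l)=\delta_{jl}$. For large $\tau$ put $Z=e^{i\tau(\Psi+\overline\Psi)}$. In the rest of this proof constants may depend on these choices, but not on $\tau$.

We claim that
\begin{equation}
\Big|\int_\Omega Z^{\pm1}g\,dx\Big|\le C\tau^{-3/4}\|g\|_{W^{1,4/3}},\qquad g\in W_0^{1,4/3}(\Omega).\tag{5.4}
\end{equation}
Indeed, $W^{1,4/3}\subset L^4$. Split the integral by a smooth cutoff at the distance $\epsilon$ from the points $z_j$. By H\"older's inequality, the inner part is at most $C\epsilon^{3/2}\|g\|_{L^4}$. In the outer part integrate by parts, using $\partial Z=i\tau\Psi'Z$. H\"older's inequality bounds the result by $C\tau^{-1}\epsilon^{-1/2}\|g\|_{W^{1,4/3}}$. The choice $\epsilon=\tau^{-1/2}$ gives (5.4).

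The Cauchy transforms $\partial^{-1},\overline\partial^{-1}$ map $L^2(\Omega)$ to $H^1(\Omega)$. A product of a function of $H^1_0$ and a function of $H^1$ belongs to $W_0^{1,4/3}$. Hence, by duality, (5.4) gives
\begin{equation}
\|\partial^{-1}(Z^{\pm1}g)\|_{L^2(\Omega)}+\|\overline\partial^{-1}(Z^{\pm1}g)\|_{L^2(\Omega)}\le C\tau^{-3/4}\|g\|_{H^1},\qquad g\in H^1_0(\Omega).\tag{5.5}
\end{equation}
Let $\chi\in C_0^\infty(\Omega)$ equal $1$ near $\overline D$, and put $Kg=\frac14\overline\partial^{-1}\big(\chi Z^{-1}\partial^{-1}(Zqg)\big)$. By (5.5), the norm of $K$ in $L^2(\Omega)$ is $O(\tau^{-3/4})$. So the equation $r_j=K(a_j+r_j)$ has a solution $r_j\in H^1(\Omega)$ with $\|r_j\|_{L^2}=O(\tau^{-3/4})$. In $D$ it satisfies $4\partial(Z\overline\partial r_j)=Zq(a_j+r_j)$. This means that $w_j=e^{i\tau\Psi}(a_j+r_j)$ solves $\Delta w_j=qw_j$. Interchanging $\partial$ and $\overline\partial$, we obtain solutions $\wt w_l=e^{i\tau\overline\Psi}(\overline a_l+\wt r_l)$ for $\wt q$, with the same estimate.

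By Fubini's theorem and (5.5),
\[
\int Zp\,\overline a_lr_j\,dx=-\frac14\int\chi Z^{-1}\,\overline\partial^{-1}(Zp\overline a_l)\;\partial^{-1}\big(Zq(a_j+r_j)\big)dx=O(\tau^{-3/2}).
\]
The term with $a_j\wt r_l$ is estimated in the same way. The term with $r_j\wt r_l$ is $O(\tau^{-3/2})$ by the Cauchy--Schwarz inequality. The method of stationary phase now gives
\[
\tau\int_Dp\,w_j\wt w_l\,dx=\delta_{jl}\,\frac{\pi Z(z_j)p(z_j)}{|\Psi''(z_j)|}+o(1),\qquad\tau\to\infty .
\]
Since $|Z|=1$, this $M\times M$ matrix is invertible for large $\tau$. As $M$ is arbitrary, the form (5.3) has infinite rank. This contradiction shows that $p\equiv0$. $\square$

\subsection{Proof of Theorem 5.4}

Decrease $k_0$ so that the interior Dirichlet problems for both bodies are uniquely solvable for $0<k<k_0$. Fix a regular $k$. By Theorem 5.2, the space $\mathcal L=\ker(T-\wt T)$ has finite codimension.

\emph{The shape.} We use singular solutions, following Isakov \cite{I}. Since $H=W_kE$, estimate (3.2) gives
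\[
\|H\varphi\|_{H^1(D)}\le C|\langle T\varphi,\varphi\rangle|^{1/2}+C_k\|T\varphi\|.
\]
This inequality does not depend on the choice of the origin. For $\varphi\in\mathcal L$ we may replace $T$ with $\wt T=H^*\wt A_kH$. Hence
\begin{equation}
\|H\varphi\|_{H^1(D)}\le C_k\|H\varphi\|_{H^1(\wt D)},\qquad\varphi\in\mathcal L.\tag{5.6}
\end{equation}
Let $\mathcal M$ and $\mathcal M_0$ be the closures of $H\mathcal H$ and $H\mathcal L$ in $H^1(D)\oplus H^1(\wt D)$. Then $\mathcal M_0$ has finite codimension in $\mathcal M$, and (5.6) extends to $\mathcal M_0$.

Let $\mathcal U$ be the unbounded component of the complement of the closure of $D\cup\wt D$. For $y\in\mathcal U$ we have $G_k(\cdot-y)\in\mathcal M$. Indeed, a functional which annihilates $\mathcal M$ is a source with zero far field, and the potential of this source vanishes in $\mathcal U$.

Suppose that $D\neq\wt D$. The exteriors of both domains are connected. So, after interchanging the bodies if necessary, there is a point $y\in\partial D\cap\partial\mathcal U$ outside of the closure of $\wt D$. Take $y_j\in\mathcal U$ with $y_j\to y$. The functions $G_k(\cdot-y_j)$ are bounded in $L^2(D)$ and in $H^1(\wt D)$, while their norms in $H^1(D)$ tend to infinity. Normalize them in $H^1(D)$. The resulting sequence tends to zero weakly in $\mathcal M$, so its distance from $\mathcal M_0$ tends to zero. It also tends to zero in $H^1(\wt D)$. This contradicts (5.6). Thus $D=\wt D$.

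\emph{The DtN maps.} Let $\varphi\in\mathcal L$. By Rellich's lemma, the total fields of the two bodies for the incident field $H\varphi$ coincide outside of $D$. Hence they have the same trace and the same conormal derivative on $\partial D$. The fields $H\varphi$, $\varphi\in\mathcal H$, are dense in the space of all solutions $u\in H^1(D)$ of the Helmholtz equation \cite{CK}. The operator $(I+G_kV_k)^{-1}$ maps this space isomorphically onto the space of all solutions $v\in H^1(D)$ of $\nabla\cdot(\sigma\nabla v)+k^2\beta v=0$. Therefore the DtN maps $\Lambda:v|_{\partial D}\mapsto\sigma\partial_\nu v$ and $\wt\Lambda$ agree on a subspace of finite codimension. In other words, $\Lambda-\wt\Lambda$ has finite rank.

\emph{The coefficients.} The substitution $w=\sqrt\sigma\,v$ gives
\[
\Lambda=\sqrt\sigma\,\Lambda_q\sqrt\sigma-\tfrac12\partial_\nu\sigma,\qquad q=\frac{\Delta\sqrt\sigma}{\sqrt\sigma}-k^2\frac\beta\sigma .
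\]
The full symbol of $\Lambda-\wt\Lambda$ vanishes. Its term of order $1$ gives $\sigma=\wt\sigma$ on $\partial D$. Since $\Lambda_q-\Lambda_{\wt q}$ has order at most $-1$, the term of order $0$ then gives $\partial_\nu\sigma=\partial_\nu\wt\sigma$. Hence $\Lambda_q-\Lambda_{\wt q}$ has finite rank, and $q=\wt q$ by Theorem 5.3.

Using two regular values of $k$, we obtain
\[
\frac\beta\sigma=\frac{\wt\beta}{\wt\sigma},\qquad\frac{\Delta\sqrt\sigma}{\sqrt\sigma}=\frac{\Delta\sqrt{\wt\sigma}}{\sqrt{\wt\sigma}}\qquad\text{in }D.
\]
By the second identity, the function $g=\sqrt{\wt\sigma/\sigma}$ solves $\nabla\cdot(\sigma\nabla g)=0$ in $D$. Since $g=1$ on $\partial D$, we have $g\equiv1$. Thus $\sigma=\wt\sigma$ and $\beta=\wt\beta$. $\square$

\section{Concluding remarks}

We have shown that backscattering data determine an admissible planar body together with both of its acoustic coefficients, although the linearized data determine only one combination of them. The main tool is the weighted monotonicity of Theorem 5.1, which handles the double eigenvalues of the far field operator.

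The dimension enters twice. Lemma 2.1 needs the logarithmic branch point, which is absent in odd dimensions. Sections 3--5 use the facts that harmonic functions split into holomorphic and antiholomorphic parts and that each group of small eigenvalues has dimension two. Hence the proof does not apply in 3D. Since it relies on analytic continuation, it also gives no useful stability estimate.

\end{document}
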